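# The scaling limit of positive genus random maps with large faces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider bipartite Boltzmann maps of a fixed genus $g\ge1$ whose face degrees have a heavy tail of index $\alpha\in(1,2)$. We prove that, conditioned on their number $n$ of vertices and rescaled by $n^{-1/2\alpha}$, they converge in distribution for the Gromov–Hausdorff–Prokhorov topology. No extraction is needed, and the limit depends only on $\alpha$ and $g$. It embeds cellularly in the surface of genus $g$. When $\alpha\ge3/2$, it is almost surely homeomorphic to the Sierpiński carpet of genus $g$.

## 1. Introduction

### 1.1. Motivation

A map of genus $g$ is a finite connected graph drawn on the closed orientable surface $\mathbb T_g$ of genus $g$, in such a way that its faces are open disks. Maps are considered up to orientation-preserving homeomorphisms. Ours will be bipartite and rooted at a corner.

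When the faces are small, the geometry of large random maps is understood in every genus. Uniform planar quadrangulations converge to the Brownian sphere [13, 17], which is homeomorphic to the sphere [15]. In positive genus, Bettinelli obtained subsequential limits [1] and showed that they are homeomorphic to $\mathbb T_g$ [2]. Bettinelli and Miermont [3] then proved that the limit is unique.

Other limits appear when the face degrees have infinite variance. Le Gall and Miermont [14] proved tightness for such maps. Curien, Miermont and Riera [10] recently proved uniqueness of the limit, and showed that it is a Sierpiński carpet in the dilute phase $\alpha\ge3/2$.

These last results concern the sphere only. To our knowledge, even tightness was open in positive genus. The elementary pieces used in [3] are specific to Brownian geometry. Le Gall's re-rooting argument [13] does not apply either, as it requires one model whose convergence is already known. In this work, we settle the convergence in every genus and identify the topology in the dilute phase.

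### 1.2. Main results

We fix $g\ge1$ and $\alpha\in(1,2)$. Given nonnegative weights $\mathbf q=(q_k)_{k\ge1}$, let
$$G(x):=1+\sum_{k\ge1}\binom{2k-1}{k-1}q_kx^k .$$
As in [10], we say that $\mathbf q$ is *non-generic with exponent $\alpha$* if the equation $G(x)=x$ has a smallest positive solution $z$ and, for some $s_{\mathbf q}>0$,
$$G(zx)=zx+s_{\mathbf q}\Big(\frac{1-x}2\Big)^\alpha(1+o(1)),\qquad x\uparrow1.\tag{1}$$
We assume this, together with $\gcd\{k-1:q_k>0\}=1$.

The weight of a bipartite map is $\prod_f q_{\deg(f)/2}$, where $f$ ranges over its faces. Let $\mathfrak m_n$ be a rooted bipartite map of genus $g$ with $n+1$ vertices, chosen with probability proportional to its weight. We denote by $d_{\mathfrak m_n}$ its graph metric and by $\mathrm{vol}_n$ the uniform probability measure on its vertices.

**Theorem 1.** *There is a random compact measured metric space $(\mathcal S,D^*,\mathrm{vol})$, whose law depends only on $\alpha$ and $g$, such that*
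$$\big(V(\mathfrak m_n),\,(s_{\mathbf q}n)^{-1/2\alpha}d_{\mathfrak m_n},\,\mathrm{vol}_n\big)\xrightarrow[n\to\infty]{(d)}(\mathcal S,D^*,\mathrm{vol})$$
*for the Gromov–Hausdorff–Prokhorov topology. Its Hausdorff dimension is a.s. $2\alpha$. Moreover, the total weight of the maps under consideration is equivalent to a positive constant times $n^{(2+1/\alpha)(g-1)}$.*

A *Sierpiński carpet of genus $g$* is obtained by removing from $\mathbb T_g$ the interiors of a sequence of pairwise disjoint closed disks, with dense union and diameters tending to $0$. For a given $g$, all these spaces are homeomorphic, by results of Whyburn [18] and Borsuk [4].

**Theorem 2.** *A.s., $\mathcal S$ is homeomorphic to a nowhere dense subset of $\mathbb T_g$ whose complementary components are open disks with diameters tending to $0$. If $\alpha\ge3/2$, then $\mathcal S$ is a.s. a Sierpiński carpet of genus $g$.*

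We do not address the homeomorphism type for $\alpha<3/2$, which [10] expects to be random already in the plane. In both phases, the handles of the discrete map are macroscopic.

**Proposition 3.** *The length of the shortest noncontractible cycle of $\mathfrak m_n$, divided by $n^{1/2\alpha}$, is tight in $(0,\infty)$.*

Our guiding idea comes from [2]. Following Chapuy [7], one opens the one-face map that codes the surface into a plane tree. The law of this tree is asymptotically absolutely continuous with respect to the planar law, so that properties of the labels, notably of their increase points, can be imported from the plane.

The opening of [2, 7] slices nodes of degree three. Here the nodes are macroscopic faces and may have higher degree, so we cut each cycle next to a large face instead. The labels around that face absorb the constraint of closing the cycle, and this gives an explicit density. We use it to transfer the planar metric as well as the labels. The remaining steps borrow the cutting along geodesics of [3, 13] and the use of Moore's theorem of [10, 15].

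Section 2 presents the coding and the planar results we need. We construct the limit in Section 3, prove Theorem 1 in Section 4, and prove Theorem 2 and Proposition 3 in Section 5. Three technical statements are used along the way and proved in Section 6.

## 2. Preliminaries

The letters $c$ and $C$ denote positive constants that may depend on $\mathbf q$ and $g$.

### 2.1. Coding by mobiles

A *$g$-mobile* is a one-face map of genus $g$, properly colored in black and white, and rooted at a white corner. From now on, "corner" means white corner. The white vertices carry integer labels $\ell$. The root has label $0$, and the label decreases by at most $1$ from a corner to the next one in the contour order. The weight of a mobile is $\prod q_{\deg(v)}$, where $v$ ranges over the black vertices.

Add to the face a vertex $v^\bullet$ with label $\min\ell-1$. Link every corner to its *successor*, which is the next corner with a smaller label, or $v^\bullet$ if there is none. Then erase the mobile.

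Together with a sign that orients the root, this is a weight-preserving bijection from $g$-mobiles with $n$ white vertices onto rooted pointed bipartite maps of genus $g$ with $n+1$ vertices [5, 6, 8]. Distances in the map satisfy the classical bounds
$$|\ell(c)-\ell(c')|\le d(c,c')\le \ell(c)+\ell(c')-2\max\Big(\min_{[c,c']}\ell,\ \min_{[c',c]}\ell\Big)+2,\tag{2}$$
where $[c,c']$ and $[c',c]$ are the two arcs of the contour between the corners $c$ and $c'$.

We may thus suppose that $\mathfrak m_n$ is coded by a $g$-mobile $\mathfrak u_n$ with $n$ white vertices, chosen proportionally to its weight. We write $W_n$ for the total weight of these mobiles, and $W_n^0$ for its analog in genus $0$.

Two random walks will be used. The first one, $B$, makes a step $j\ge-1$ with probability $2^{-j-2}$. It is centered, with variance $2$. Given an unlabeled plane mobile, the labels around a black vertex of degree $k$ follow $B$ conditioned on $B_k=0$, independently for distinct black vertices. Set $\mu(k):=\binom{2k-1}{k-1}q_kz^k$. By (1) and a Tauberian theorem,
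$$\sum_k(k-1)\mu(k)=1,\qquad \sum_{j>k}\mu(j)\sim ck^{-\alpha}.\tag{3}$$

Plane mobiles, including the one reduced to a white vertex, have total weight $z$. Under the normalized weights, the white vertices form a Galton–Watson tree whose offspring law $\nu$ has generating function $x/(1+zx-G(zx))$. This law is critical and aperiodic, and its tail is of order $k^{-\alpha}$.

The second walk, $S$, has steps of law $\nu(\cdot+1)$. A forest of $K$ such trees has $m$ white vertices with probability $\frac Km\mathbb P(S_m=-K)$. The local limit theorem gives $W_n^0\sim cn^{-1-1/\alpha}$. We also have
$$\mathbb P(S_m=-K)\le Cm^{-1/\alpha}e^{-cK/m^{1/\alpha}},\qquad K\ge0.\tag{4}$$
Indeed, one half of the walk must contribute at most $-K/2$. We bound the probability of this by Chernoff's inequality, using $\mathbb E[e^{-\lambda S_1}]\le1+C\lambda^\alpha$ with $\lambda=m^{-1/\alpha}$, and apply the local limit theorem to the other half.

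### 2.2. Decomposition of a $g$-mobile

The *core* of a mobile is what remains after repeatedly deleting the vertices of degree one other than the root vertex. Its *nodes* are the root vertex and the vertices of degree at least three in the core. Erasing its other vertices yields a rooted one-face map with colored vertices, called the *scheme*. There are finitely many schemes. The scheme and the mobile are *regular* if the root has degree one in the scheme and all other nodes are black.

Consider a black vertex of degree $k$ with $d$ edges in the core. These edges split the $k$ steps around it into $d$ *arcs*, of lengths $k_1,\dots,k_d\ge1$. When $d=2$, we call the vertex a *link*, and $\min(k_1,k_2)$ its *width*.

Each edge of the scheme corresponds to a *chain*. This is a path of the core that begins and ends with a white vertex and whose black vertices are links. The width of a chain is the largest width of its links, or $0$ if it has none. Set
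$$\kappa:=(2+1/\alpha)g-1-1/\alpha .$$

**Lemma 4.** *We have $W_n=O(n^\kappa)$, and non-regular mobiles contribute $o(n^\kappa)$. For $\eta>0$ and $n$ large, the mobiles having a chain of width at most $\eta n^{1/\alpha}$ contribute at most $C\eta^cn^\kappa$.*

The proof is given in Section 6.1.

### 2.3. The planar case

Let $X$ be the normalized excursion of the spectrally positive stable process with Laplace exponent $\lambda^\alpha$. We view time as the circle $\mathbb R/\mathbb Z$. The jumps of $X$ are called *loops* and are indexed by $f=1,2,\dots$ in decreasing order of size.

The loop $f$ occurs at time $s_f$ and has size $\Delta_f$. Let $t_f$ be the time at which $X$ returns to $X_{s_f-}$. The *position* of $t\in[s_f,t_f]$ on $f$ is
$$\pi_f(t):=X_{s_f}-\inf_{[s_f,t]}X .$$
We extend $\pi_f$ by $0$ before $s_f$ and by $\Delta_f$ after $t_f$. The times of $(s_f,t_f)$ are said to *descend* from $f$. We also set
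$$F_f:=\Big\{t\in[s_f,t_f]:X_t=\inf_{[s_f,t]}X\Big\}.$$

We write $s\simeq t$ if $\pi_f(s)=\pi_f(t)$ modulo $\Delta_f$ for every $f$. This closed relation defines the stable looptree [9]. A *pinch time* is a time whose class is not a singleton.

Given $X$, let $\beta_f$ be independent Brownian bridges of durations $\Delta_f$. The label process is the continuous version of $Z:=\sum_f\beta_f\circ\pi_f$. Set
$$D_0^\circ(s,t):=Z_s+Z_t-2\max\Big(\min_{[s,t]}Z,\ \min_{[t,s]}Z\Big).\tag{5}$$
Let $D_0^*$ be the largest pseudo-metric that is bounded by $D_0^\circ$ and vanishes on $\simeq$. We write
$$\omega:=\big((\Delta_f,s_f,t_f,\pi_f,\beta_f)_{f\ge1},Z\big).$$

A plane mobile with $n$ white vertices has an analogous *coding*. Its corners are placed at equally spaced times, and its black vertices are ranked by decreasing degree. The position of a corner on a black vertex is the index of the neighbor through which it is reached. Degrees and positions are divided by $\rho_n:=\frac12(s_{\mathbf q}n)^{1/\alpha}$, while labels and distances are divided by $\sqrt{2\rho_n}$. Codings are endowed with the product topology, functions being compared uniformly.

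**Proposition 5** ([10, 14, 16]). *For a plane Boltzmann mobile with $n$ white vertices, the following convergences hold jointly in distribution.*

1. *The coding converges to $\omega$.*
2. *The distances between corners in the associated planar map converge uniformly to $D_0^*$.*
3. *If the white vertices are ordered by their last corners, the time of the last corner of the $\lceil nt\rceil$th one converges to $t$, uniformly in $t$.*

In these references, item 1 is expressed through the Łukasiewicz path, which converges to $X$. The data attached to a given loop are read off this path and the label process.

Following [2], we call $s$ a *right-increase point* if $Z\ge Z_s$ on some interval $[s,s+\delta]$ with $\delta>0$. *Left-increase points* are defined symmetrically. An *increase point* is a point of either kind.

**Proposition 6** ([10]). *The following hold almost surely.*

1. *We have $D_0^*(s,t)=0$ if and only if $s\simeq t$ or $D_0^\circ(s,t)=0$. The quotient metric space has Hausdorff dimension $2\alpha$.*
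2. *No pinch time is an increase point.*
3. *If $\alpha\ge3/2$, the boundaries of the faces are simple and disjoint. That is, if $s\in F_f$, $t\in F_{f'}$ and $D_0^*(s,t)=0$, then $f=f'$ and $s\simeq t$.*

## 3. Opening a mobile

### 3.1. The discrete opening

For each regular scheme, we fix a spanning tree, and we number and orient the $2g$ remaining edges. Let $\mathfrak u$ be a regular mobile in which the corresponding $2g$ chains have positive width. In the $i$th chain, let $f_i$ be the first link of maximal width, and let $v_i$ be the white vertex that follows it.

The contour reaches $v_i$ from $f_i$, explores a forest $A$, and leaves by the other core edge. It also returns by that edge, explores a forest $A'$, and leaves toward $f_i$. We slice $v_i$ into two white vertices with the same label. The vertex $a_i$ keeps $A$ and the edge to $f_i$. The vertex $b_i$ keeps $A'$ and the other core edge.

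The result is a plane mobile $\mathfrak t$ with $2g$ more white vertices, the same weight and the same corners. The two contour orders differ only in that, for each $i$, the corners following the last corners of $a_i$ and $b_i$ are exchanged.

Conversely, consider a plane mobile with $4g$ marked white vertices $a_i,b_i$. Its *reduced tree* is the subtree spanned by the root and the marks, in which the other vertices of degree two are erased. The *branch* of a mark is the path corresponding to its edge in the reduced tree. The marking is *admissible* if it satisfies two conditions.

- **(A1)** The reduced tree, with its colors and the names of its leaves, is obtained from a regular scheme by cutting the $2g$ chosen edges.
- **(A2)** The parent $f_i$ of $a_i$ is a link of the branch of $a_i$. It is the first widest link of the chain formed by the branches of $a_i$ and $b_i$.

The opening is then a weight-preserving bijection onto the plane mobiles with an admissible marking such that $\ell(a_i)=\ell(b_i)$ for all $i$.

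### 3.2. The continuous opening

A marking of $\omega$ consists of loops $f_i$, positions $u_i\in(0,\Delta_{f_i})$ and times $b_i$, for $1\le i\le2g$. For almost every $u_i$, there is a unique time $a_i$ such that $\pi_{f_i}(a_i)=u_i$.

For almost every marking, any two marks descend from a last common loop, on which their positions differ. This is the usual description of the branch points of the stable tree [9]. These loops define a reduced tree, whose branch points we color black, so that (A1) makes sense.

The width of a loop $f$ from which a single mark $x$ descends is $\min(\pi_f(x),\Delta_f-\pi_f(x))$. Condition (A2) now requires that no mark other than $a_i$ descend from $f_i$, and that $f_i$ be wider than every other loop from which $a_i$ alone, or $b_i$ alone, descends.

Let $p_v$ be the centered Gaussian density with variance $v$. We define a measure $\mathbb Q$ by
$$\mathbb Q(\Phi):=\mathbb E\bigg[\sum_{f_1,\dots,f_{2g}}\int\prod_{i}du_i\,db_i\ \mathbf 1_{\rm adm}\prod_{i}p_{v_i^*}\big(Z_{b_i}-Z_{s_{f_i}}\big)\ \Phi\big(\omega',(a_i,b_i)_i\big)\bigg],\tag{6}$$
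where $v_i^*:=u_i(\Delta_{f_i}-u_i)/\Delta_{f_i}$. Here $\omega'$ is obtained from $\omega$ by replacing each $\beta_{f_i}$ with an independent bridge, conditioned to take the value $Z_{b_i}-Z_{s_{f_i}}$ at $u_i$. In particular, $a_i$ and $b_i$ have the same label in $\omega'$.

**Proposition 7.** *The measure $\mathbb Q$ is finite and nonzero. Let $\bar{\mathbb Q}$ be its normalization.*

1. *We have $W_n\sim cn^\kappa$, and $\mathfrak u_n$ can be opened with probability tending to $1$.*
2. *The coding of the opened mobile $\mathfrak t_n$, together with the times of the last corners of its marks, converges in distribution to $\bar{\mathbb Q}$. Items 2 and 3 of Proposition 5 hold jointly with this convergence.*
3. *Under $\bar{\mathbb Q}$, the law of the unmarked coding is absolutely continuous with respect to the law of $\omega$.*

In particular, Proposition 6 holds under $\bar{\mathbb Q}$. We need two further properties.

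**Lemma 8.** *The following hold $\bar{\mathbb Q}$-almost surely.*

1. *The marks are distinct, and are neither pinch times nor increase points. No $b_i$ belongs to a set $F_f$.*
2. *If $\alpha\ge3/2$, there are no distinct $s,t\in\bigcup_fF_f$ with $Z_s=Z_t$ such that $s$ is a right-increase point and $t$ is a left-increase point.*

These two statements are proved in Sections 6.2 and 6.3.

### 3.3. The limiting space

We work under $\bar{\mathbb Q}$. The marks cut the time circle into $4g$ closed intervals, which we call *slices*. Let $J$ be their disjoint union. A mark $x$ gives two points of $J$: the right endpoint $x^-$ of one slice and the left endpoint $x^+$ of the next.

Identifying $x^-$ with $x^+$ for each mark gives back the *first circle*. Identifying instead $a_i^-$ with $b_i^+$, and $b_i^-$ with $a_i^+$, gives the *second circle*. It is a single circle by (A1), and $Z$ is continuous on it.

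Let $D^\circ$ be defined by (5) on the second circle. We view $\simeq$, $D_0^\circ$, $D_0^*$ and $D^\circ$ as defined on $J$. Let $D^*$ be the largest pseudo-metric on $J$ that is bounded by $D^\circ$ and vanishes on $\simeq$. We set
$$\mathcal S:=J/\{D^*=0\},$$
and we let $\mathrm{vol}$ be the image of Lebesgue measure.

## 4. Points identifications and convergence

By Skorokhod's theorem, we may assume that the convergences of Proposition 7 hold almost surely. We fix an outcome for which they hold, together with Proposition 6 and Lemma 8. The arguments of Sections 4 and 5 are then deterministic.

After a time change tending to the identity, the discrete marks sit at the limiting ones. Every corner then has a time in $J$. For $s\in J$, let $c_n(s)$ be a nearest corner in the same slice, and let $d_n(s,t)$ be the rescaled distance in $\mathfrak m_n$ between $c_n(s)$ and $c_n(t)$.

By (2) and the Arzelà–Ascoli theorem, every subsequence has a further subsequence along which $d_n$ converges uniformly to a continuous pseudo-metric $D$. It satisfies
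$$|Z_s-Z_t|\le D(s,t)\le D^\circ(s,t).\tag{7}$$
We fix such a subsequence, and our goal is to show that $D=D^*$.

### 4.1. Seams

For a slice $[x,y]$, the two sets
$$\Big\{s:Z_s=\min_{[x,s]}Z\Big\}\quad\text{and}\quad\Big\{s:Z_s=\min_{[s,y]}Z\Big\}$$
are called *seams*. They are closed, and two times of the same seam satisfy
$$D^\circ(s,t)=D_0^\circ(s,t)=|Z_s-Z_t|.\tag{8}$$
Let $\Gamma$ be the union of the $8g$ seams. Let $\approx$ be the equivalence relation on $J$ generated by $\simeq$ and $\{D^\circ=0\}$.

**Lemma 9.** *A nontrivial class of $\approx$ is of one of the following three types:*

- *a quadruple $\{a_i^\pm,b_i^\pm\}$;*
- *a class of pinch times for $\simeq$;*
- *a class of increase points for $\{D^\circ=0\}$.*

*In particular, $\approx$ is closed. The set $\Gamma$ contains no pinch time. It is a union of classes for both $\approx$ and $\{D_0^*=0\}$, and these two relations coincide on $J\setminus\Gamma$.*

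*Proof.* If $D^\circ(s,t)=0$ for two distinct points of the second circle, then $Z\ge Z_s=Z_t$ on one of the two arcs between them. Both are therefore increase points. By Proposition 6 and Lemma 8, they are neither pinch times nor marks. This gives the list of classes, and shows that $\approx$ is the union of three closed relations.

Every point of $\Gamma$ is a mark or an increase point, so it is not a pinch time.

Finally, suppose that $Z\ge Z_s=Z_t$ on an arc from $s$ to $t$ of either circle. If this arc leaves a slice, then $s$ and $t$ both belong to $\Gamma$. If it does not, it is an arc of both circles, and $s\in\Gamma$ is equivalent to $t\in\Gamma$. We conclude with item 1 of Proposition 6. ∎

### 4.2. Comparison with the planar map

**Lemma 10.** *We have $D\le D^*$. Moreover, let $s\in J\setminus\Gamma$, and let $r>0$ be such that $D_0^*(s,\Gamma)>4r$. Then $D=D^*=D_0^*$ on the $D_0^*$-ball of radius $r$ around $s$, and*
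$$D(s,t)\ge\min(D_0^*(s,t),r)\qquad\text{for all }t\in J.$$

*Proof.* The point is that opening the mobile only modifies edges attached to the seams.

Let $\mathfrak m_n^0$ be the planar map coded by $\mathfrak t_n$. Let $V_n$ be the set of its vertices at rescaled distance at most $3r$ from $c_n(s)$. The times of their corners do not accumulate on $\Gamma$. For $n$ large, $V_n$ thus contains no marked vertex, no vertex of minimal label, and not $v^\bullet$.

Suppose that, for infinitely many $n$, an edge incident to $V_n$ belongs to only one of $\mathfrak m_n$ and $\mathfrak m_n^0$. This edge joins a corner to its successor, and the contour arc between them leaves a slice. Before its endpoint, the labels on this arc are at least that of its initial corner. The times of both corners therefore accumulate on $\Gamma$, which is impossible.

The balls of radius $3r$ around $c_n(s)$ in the two maps hence coincide for $n$ large. Passing to the limit gives the lower bound on $D(s,t)$, and the equality $D=D_0^*$ on the ball of radius $r$.

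Pinch times lie outside $\Gamma$, so it follows that $D$ vanishes on their classes. It also vanishes on each quadruple $\{a_i^\pm,b_i^\pm\}$. This follows from (7) and from the fact that $a_i$ and $b_i$ are the same vertex of $\mathfrak m_n$. Thus $D$ vanishes on $\simeq$, and $D\le D^*$.

It remains to see that $D^*\le D_0^*$ on the ball. The distance $D_0^*$ between two of its points is an infimum of sums $\sum_kD_0^\circ(s_k,t_k)$, where $t_k\simeq s_{k+1}$. We may restrict ourselves to sums smaller than $3r$.

Suppose that the arc realizing the maximum in (5) for some pair $(s_k,t_k)$ leaves the slice of $s_k$. Let $u$ be a time at which $Z$ is minimal on this arc between $s_k$ and the end of that slice. Then $u\in\Gamma$ and $D_0^\circ(s_k,u)\le D_0^\circ(s_k,t_k)$. This gives $D_0^*(s,\Gamma)\le4r$, a contradiction.

All these arcs therefore stay inside slices, so that $D^\circ(s_k,t_k)\le D_0^\circ(s_k,t_k)$ for every $k$. ∎

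**Lemma 11.** *We have $D(s,t)=0$ if and only if $s\approx t$.*

*Proof.* By Lemma 10, $D$ is a continuous pseudo-metric on the compact metrizable space $\mathcal X:=J/\!\approx$. By Lemmas 9 and 10, it separates any point outside the image of $\Gamma$ from every other point.

Map each vertex of $\mathfrak m_n$ to the class of the time of one of its corners. For $v^\bullet$, use a corner of minimal label. We claim that the images of adjacent vertices are uniformly close in $\mathcal X$ as $n\to\infty$.

Indeed, two corners of the same vertex of $\mathfrak t_n$ have the same position on every black vertex, modulo its degree. Their limiting times are thus related by $\simeq$. The limiting times of a corner and its successor are at $D^\circ$-distance $0$, and so are those of two corners of minimal label. The claim follows by compactness.

Now suppose that $D(x,y)=0$ for distinct $x,y\in\mathcal X$. Take geodesics of $\mathfrak m_n$ between approximations of $x$ and $y$. Along a subsequence, their images converge in the Hausdorff sense to a compact set $A\subseteq\mathcal X$. By the claim, $A$ is connected. It contains $x$ and $y$, and has $D$-diameter $0$.

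By the first paragraph, $A$ is contained in the image of $\Gamma$. By (7), $Z$ is constant on $A$. By (8), $A$ then has at most $8g$ points. A finite connected set is a singleton, which is a contradiction. ∎

### 4.3. Proof of Theorem 1

By Lemma 11, $D$ is a metric on $\mathcal X$. So is $D^*$, since $D\le D^*\le D^\circ$ and $D^*$ vanishes on $\approx$. Both metrics are continuous, so they induce the quotient topology. In particular, $\mathcal S=\mathcal X$.

The space $(\mathcal X,D)$ is a Gromov–Hausdorff limit of rescaled graphs, so it is geodesic. Let $\gamma:[0,L]\to\mathcal X$ be a $D$-geodesic parametrized by length. Let $T$ be the largest $t$ such that $D^*(\gamma(0),\gamma(t))\le t$, and suppose that $T<L$. There are two cases.

- The path $\gamma$ avoids the image of $\Gamma$ on some interval $(T,T+\delta]$. On this interval, $D$ and $D^*$ agree locally, by Lemma 10. By compactness and continuity, $D^*(\gamma(T),\gamma(T+\delta))\le\delta$.
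- The path $\gamma$ visits one given seam at times $t_k>T$ that decrease to $T$. Then $\gamma(T)$ belongs to this seam too. By (7) and (8), $D^*(\gamma(T),\gamma(t_1))=t_1-T$.

Both cases contradict the definition of $T$. Hence $T=L$, and $D=D^*$.

The limit does not depend on the subsequence, so $d_n\to D^*$ uniformly along the whole sequence. Together with item 3 of Proposition 5, this yields the Gromov–Hausdorff–Prokhorov convergence.

Outside finitely many segments, $\mathcal S$ is locally isometric to the planar space with finitely many segments removed. Its dimension is therefore $2\alpha$. Finally, the total weight of the rooted maps is $2W_n/(n+1)$, and $\kappa-1=(2+1/\alpha)(g-1)$. ∎

## 5. The topology of the limit

### 5.1. Proof of Theorem 2

We build a copy of $\mathbb T_g$ that contains the slices, and collapse convex sets in it so as to realize the relation $\approx$.

Let $\mathbb D_1$ and $\mathbb D_2$ be closed round disks, bounded respectively by the first and the second circle. Glue them along the slices, and call $\Sigma$ the resulting space. It is a closed surface with a cell decomposition having $2$ faces, $4g$ edges and $2g$ vertices. It is orientable, because both circles run through each slice in the same direction. Hence $\Sigma$ is homeomorphic to $\mathbb T_g$.

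*The disk $\mathbb D_2$.* The classes of $\{D^\circ=0\}$ do not cross, so their convex hulls are disjoint. These hulls cover $\mathbb D_2$. To see this, take $w\in\mathbb D_2$, and let $h$ be maximal such that $w$ lies in the hull of a component $I$ of $\{Z\ge h\}$. By maximality, $w$ is not in the hull of a compact subarc of $I\cap\{Z>h\}$. It is therefore in the hull of $I\cap\{Z=h\}$, and this set is a class.

*The disk $\mathbb D_1$.* The hulls of the classes of $\simeq$ form the stable lamination. By [12], its complementary components are the interiors $O_f$ of the hulls of the sets $F_f$. The boundary of $O_f$ consists of $F_f$ and of chords joining equivalent times.

Let $\mathcal G$ be the family made of all the above hulls of classes that are not points, and of the remaining points of $\Sigma$. By Lemma 9, it is a partition of $\Sigma$. Its nontrivial elements avoid the $2g$ vertices, so each of them is an embedded copy of a compact convex set. The associated relation is closed, because $\simeq$ and $\{D^\circ=0\}$ are closed.

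Thus $\mathcal G$ is an upper semicontinuous decomposition of $\Sigma$ into cell-like sets. Moore's theorem for surfaces [11, Section 25] states that the quotient of a closed surface by such a decomposition is homeomorphic to that surface. Hence $\Sigma/\mathcal G$ is homeomorphic to $\mathbb T_g$.

The relation induced by $\mathcal G$ on $J$ is $\approx$. The image of $J$ in $\Sigma/\mathcal G$ is therefore homeomorphic to $\mathcal S$. Its complement is the union of the images of the open disks $O_f$, on which the projection is a homeomorphism. The times $s_f$ are dense in $J$, so $\mathcal S$ is nowhere dense.

For $f'\ne f$, the function $\pi_{f'}$ is constant on $F_f$, modulo $\Delta_{f'}$. Any Hausdorff limit of the sets $F_f$ as $f\to\infty$ is thus contained in one class of $\simeq$. It follows that the diameters of the images of the sets $\overline{O_f}$ tend to $0$. This proves the first assertion.

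Suppose now that $\alpha\ge3/2$. By item 3 of Proposition 6, distinct sets $F_f$ contain no times related by $\simeq$. By Lemma 8, no two distinct times of $\bigcup_fF_f$ are identified through $D^\circ$ or through the marks.

The images of the sets $\overline{O_f}$ are therefore pairwise disjoint. On each of these sets, the projection only collapses disjoint arcs of the boundary, so each image is a closed disk. Hence $\mathcal S$ is a Sierpiński carpet of genus $g$. ∎

### 5.2. Proof of Proposition 3

The fundamental cycles of a breadth-first spanning tree generate the fundamental group. The length under study is thus at most twice the diameter plus one, which gives the upper bound.

For the lower bound, suppose that along a subsequence there are noncontractible cycles $\gamma_n$ whose rescaled lengths tend to $0$. By Lemma 11, we may assume that the times of all the corners of their vertices accumulate on a single class $x$ of $\approx$.

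Suppose first that $x$ is a class of pinch times or of marks. It contains no increase point, so each edge of $\gamma_n$ spans a contour arc of vanishing duration. Pushing the edges onto these arcs, we see that $\gamma_n$ is homotopic to a closed path of $\mathfrak u_n$ that only uses edges visited at times close to $x$.

If $x$ consists of pinch times, this path avoids the sliced vertices. If $x$ consists of marks, it avoids the edges joining the $f_i$ to their parents. In both cases it lies in a forest, so $\gamma_n$ is contractible.

In the remaining case, consider the core of $\mathfrak u_n$ without the chain leading to the root. Its complement in $\mathbb T_g$ is an open disk. Each of its white vertices is either sliced, or has two corners that separate two marks in the contour of $\mathfrak t_n$. The times of such a vertex can only accumulate on marks or on pinch times. For $n$ large, $\gamma_n$ therefore avoids these vertices and lies in the disk. It is again contractible, a contradiction. ∎

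## 6. Transferring results from the planar case

### 6.1. Proof of Lemma 4

We first sum over the trees attached to the core. We then bound the cost of closing the cycles in two ways, one using the chains and one using the nodes. Neither bound suffices for all $\alpha$, but a geometric mean of the two does.

Fix a scheme with $V$ nodes and $E$ edges, so that $V-E=1-2g$.

*The attached trees.* Add to the core all the white neighbors of its black vertices. Let $K$ be the number of edges of this extended core. It is also its number of corners, and the sum of its black degrees. Its black vertices have degree at least two, so Euler's formula gives $K\le2(n+2g)$.

The mobile is recovered by grafting a plane mobile in each corner, and two in the corner that contains the root. This forest of $K+1$ trees has a prescribed number of white vertices, which lies between $n$ and $Cn$. By (4), its total weight is at most
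$$Cn^{-1}z^Ke^{-\varepsilon K},\qquad\varepsilon:=cn^{-1/\alpha}.$$

Consider a black vertex of the core, with arcs $k_1,\dots,k_d$ of total length $k$. Let $x_1,\dots,x_d$ be the label increments along these arcs; their sum is $0$. There are $4^k\prod_j\mathbb P(B_{k_j}=x_j)$ ways to label its other neighbors. Including its share of $z^Ke^{-\varepsilon K}$, this vertex contributes
$$\frac{\mu(k)e^{-\varepsilon k}}{\mathbb P(B_k=0)}\prod_{j=1}^d\mathbb P(B_{k_j}=x_j).\tag{9}$$

For a link, (9) is $\mu(k)e^{-\varepsilon k}$ times a probability mass function in $x_1$. By the local limit theorem, this function is bounded by $C\min(k_1,k_2)^{-1/2}$. Given all the arc lengths, the law of the label increment along a chain of width $r$ thus has atoms of size at most $C(1\vee r)^{-1/2}$.

*The labels.* Form an auxiliary graph by replacing each node of degree $d$ in the scheme with a cycle made of its $d$ arcs. For a white node, we use $d$ arcs of length $0$. This graph has $2E$ vertices and $3E$ edges, which are the chains and the arcs.

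We must sum, over the labels of its vertices, a product of one probability mass function per edge. Each of these functions is bounded by $C(1\vee r)^{-1/2}$, where $r$ is the width of the chain or the length of the arc. For any spanning tree, the sum is at most the product of these bounds over the $E+1$ edges outside the tree.

We use two spanning trees. The first omits exactly one arc at each node. The second contains all the chains. Choose $\lambda$ such that
$$\alpha-1<\lambda<\min(1,2\alpha-2),$$
and take the geometric mean of the two bounds, with weights $\lambda$ and $1-\lambda$. Each edge then contributes $C(1\vee r)^{-\theta/2}$ for some $\theta\in[0,1]$.

For a chain $e$, we have $\theta_e\le\lambda$. For a node $v$ of degree $d_v$, let $m_v$ be the sum of the exponents $\theta$ of its arcs, and set $\sigma_v:=d_v-\frac12-\frac12m_v$. Since $m_v\le\lambda+(1-\lambda)d_v$, we have
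$$\sigma_v\ge\tfrac12(d_v-1)(1+\lambda),\qquad \sum_e\theta_e+\sum_vm_v=E+1.\tag{10}$$
In particular, $\sigma_v>\alpha$ whenever $d_v\ge3$. A root of degree one has $\sigma_v=0$.

*The chains.* By (3), the formula $\mu(k_1+k_2)$ defines a probability measure on pairs $k_1,k_2\ge1$. Under this measure,
$$\mathbb P(\min(k_1,k_2)>r)\ge cr^{1-\alpha}\quad(r\ge1),\qquad \mathbb E[e^{-\varepsilon(k_1+k_2)}]\le1-c\varepsilon^{\alpha-1}.$$
Summing a geometric series, we find that the chains of width at most $r$ have total mass at most $C\min(r,1/\varepsilon)^{\alpha-1}$.

As $\theta_e<2\alpha-2$, a dyadic summation shows that the chain $e$ contributes at most $C\varepsilon^{1-\alpha+\theta_e/2}$. If its width is at most $\eta n^{1/\alpha}$, this bound gains a factor $C\eta^{\alpha-1-\theta_e/2}$.

*The nodes.* Summing over the arc lengths and using (3), we see that a black node contributes at most
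$$C\sum_k\mu(k)\,k^{1/2}\,k^{d_v-1-m_v/2}\,e^{-\varepsilon k}\le C\varepsilon^{\alpha-\sigma_v},$$
because $\sigma_v>\alpha$. A white node contributes $1$.

*Conclusion.* By (10),
$$\sum_e\Big(1-\alpha+\frac{\theta_e}2\Big)+\sum_v(\alpha-\sigma_v)=\Big(\alpha+\frac12\Big)(1-2g)+\frac12=-\alpha\kappa .$$
The scheme therefore contributes at most
$$Cn^{\kappa}\cdot n^{-1}\prod_{v\text{ white}}\varepsilon^{\sigma_v-\alpha}.$$

The factor of the root, multiplied by $n^{-1}$, is at most $C\varepsilon^{\sigma_v}$. It is bounded, and it tends to $0$ unless the root has degree one. Every other white node gives a factor that tends to $0$. The three assertions follow. ∎

### 6.2. Proof of Proposition 7

Set $N:=n+2g$ and $\rho:=\rho_N$. Let $\mathfrak t$ be a plane Boltzmann mobile with $N$ white vertices. For $\eta>0$, define
$$\mathbb Q_n^\eta(\Phi):=N^{-2g}(\rho/2)^{-g}\ \mathbb E\Big[\sum\Phi(\text{marked coding})\Big].$$
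The sum is over the admissible markings such that, for all $i$, $\ell(a_i)=\ell(b_i)$ and $f_i$ has width at least $\eta\rho$.

Consider the regular $g$-mobiles whose $2g$ chosen chains have width at least $\eta\rho$. By Section 3.1, the image of their weight measure under the opening is
$$W_N^0\,N^{2g}(\rho/2)^g\ \mathbb Q_n^\eta.\tag{11}$$
The prefactor is equivalent to $cn^\kappa$. We denote by $\mathbb Q^\eta$ the restriction of $\mathbb Q$ to the markings in which every $f_i$ has width at least $\eta$.

*Step 1: large faces.* Let $Y_n$ be the sum of the black degrees of $\mathfrak t$ that are at least $2\eta\rho$, divided by $\rho$. We claim that all the moments of $Y_n$ are bounded in $n$.

Let $\xi_v$ be the number of white grandchildren of a white vertex $v$. For $n$ large,
$$Y_n\le2\rho^{-1}\sum_v\xi_v\mathbf 1_{\{\xi_v\ge\eta\rho\}}.$$
By the cycle lemma, the multiset of the $\xi_v$ is distributed as that of $N$ independent variables of law $\nu$, conditioned to sum to $N-1$. By (4), any fixed number of these variables take the values $k_1,k_2,\dots$ with probability at most $C\prod_i\nu(k_i)e^{-ck_i/\rho}$. Since $N\nu([\eta\rho,\infty))$ is bounded, the claim follows by expanding the powers of the sum.

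*Step 2: convergence of $\mathbb Q_n^\eta$.* Let $\Phi$ be bounded and continuous. We may assume that the convergences of Proposition 5 hold almost surely.

Fix ranks $f_i$, positions $u_i$ and times $b_i$. As discrete marks, take the $\lceil\rho u_i\rceil$th child of the black vertex of rank $f_i$, and the $\lceil Nb_i\rceil$th white vertex. For almost every $(u_i,b_i)_i$, the times of these marks converge to $a_i$ and $b_i$.

The indicator of admissibility converges as well. Indeed, any two marks have different positions on their last common loop. For $n$ large, the corresponding black vertex is thus the last common ancestor of the discrete marks, and this determines the reduced tree. Moreover, only finitely many loops are large enough to compete with the $f_i$ in (A2), and their widths converge. For almost every $u_i$, the width of $f_i$ differs from all of these widths and from $\eta$.

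In an admissible marking, the $f_i$ are distinct, none descends from another, and no $b_j$ descends from any of them. Condition on the unlabeled mobile and on the label increments around all other black vertices. This determines the labels of the $b_i$ and of the parents of the $f_i$.

The events $\{\ell(a_i)=\ell(b_i)\}$ are then independent. Their probabilities are of the form $\mathbb P(B_j=x\mid B_k=0)$, with $j\ge\eta\rho$ and $k-j\ge\eta\rho$. After multiplication by $\sqrt{2\rho}$, they are bounded by a constant $C_\eta$. By the local limit theorem, they converge to the Gaussian densities in (6).

Given these events, the labels around $f_i$ form two independent random walk bridges. By the invariance principle for bridges, they converge to the conditioned Brownian bridge used in (6). The label process depends on them only through composition with the position functions, which converge uniformly. The modified coding therefore converges in law to $\omega'$.

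The sums over the marks are integrals with respect to $\rho\,du_i$ and $N\,db_i$, which accounts for the normalization of $\mathbb Q_n^\eta$. The whole integral is bounded by $C_\eta\|\Phi\|_\infty Y_n^{2g}$. By dominated convergence and Step 1,
$$\mathbb Q_n^\eta(\Phi)\longrightarrow\mathbb Q^\eta(\Phi).$$

*Step 3: removing the cutoff.* By Lemma 4 and (11), the masses $\mathbb Q^\eta(1)$ are bounded uniformly in $\eta$. Hence $\mathbb Q$ is finite.

To see that it is nonzero, take a regular scheme with a single black node, and fix a loop of $\omega$. Subtrees are attached to this loop at a dense set of positions. Choose $2g$ of them, and in the $i$th one let $f_i$ be the largest loop, with $u_i$ close to $\Delta_{f_i}/2$. Then choose the $b_i$ in further subtrees, placed in the order prescribed by the scheme, and whose loops are all shorter than the widths of the $f_i$. This produces a set of admissible markings of positive measure.

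By Lemma 4, the mobiles not accounted for in (11) have weight at most $(C\eta^c+o(1))n^\kappa$. Letting $n\to\infty$ and then $\eta\to0$ proves item 1, as well as the convergence of the marked coding to $\bar{\mathbb Q}$.

*Step 4: absolute continuity.* Let $H_n(\mathfrak t)$ be the number of markings in the sum defining $\mathbb Q_n^\eta$, divided by $N^{2g}(\rho/2)^g$. We show that $H_n$ is bounded in $L^2$.

Fix the $f_i$ and the $b_i$, subject to the non-descendance conditions of Step 2. Let $L_i$ be the number of children of $f_i$ that have label $\ell(b_i)$ and whose index $j$ satisfies $\eta\rho\le j\le k-\eta\rho$, where $k$ is the degree of $f_i$. For two such indices $j\le j'$,
$$\mathbb P(B_j=B_{j'}=x\mid B_k=0)\le\frac{C\sqrt k}{\eta\rho\,\sqrt{1+j'-j}} .$$
Under the conditioning of Step 2, the $L_i$ are thus independent, with second moments at most $Ck^2/(\eta\rho)\le C_\eta\,\rho\,Y_n^2$.

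There are at most $(C_\eta NY_n)^{2g}$ choices for the $f_i$ and the $b_i$. The Cauchy–Schwarz inequality gives $\mathbb E[H_n^2]\le C_\eta\mathbb E[Y_n^{8g}]$, which is bounded by Step 1.

Consequently, for every sequence of sets $A_n$ of labeled plane mobiles,
$$\limsup_n\mathbb P(\mathfrak t_n\in A_n)\le C\eta^c+C_\eta\limsup_n\mathbb P(\mathfrak t\in A_n)^{1/2}.\tag{12}$$

Apply (12) to the triple made of the coding, the planar distances and the times of the white vertices. Using complements of compact sets, we see that this triple is tight for $\mathfrak t_n$. Using small neighborhoods of compact null sets, we see that each of its subsequential limit laws is absolutely continuous with respect to the limit law in Proposition 5.

This proves item 3. In any such limit, the planar distance is the function $D_0^*$ of the coding, and the white vertices are uniformly distributed in time. This completes the proof of item 2. ∎

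### 6.3. Proof of Lemma 8

*Item 1.* It suffices to argue for almost every marking in (6). The marks are then distinct, and they are not pinch times. The sets $F_f$ are Lebesgue-negligible, so $b_i$ lies in none of them.

The conditioned bridge on $f_i$ takes values smaller than its value at $u_i$ arbitrarily close to $u_i$, on both sides. Since $\pi_{f_i}^{-1}(u_i)=\{a_i\}$, the time $a_i$ is not an increase point.

The labels near $b_i$ are not affected by the resampling. For almost every time $b$, there is a sequence of loops $f$ from which $b$ descends and whose intervals $[s_f,t_f]$ shrink to $b$. Given $X$, each variable $Z_b-Z_{s_f}=Z_b-Z_{t_f}$ is a nondegenerate centered Gaussian variable. The event that infinitely many of them are positive thus has probability at least $1/2$. It is a tail event for the independent bridges, so it has probability $1$. Hence $b$ is not an increase point.

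*Item 2.* By Proposition 7, it suffices to prove the statement for $\omega$. The planar result only excludes pairs $s,t$ between which the labels stay above $Z_s$. We reduce to this situation by lowering the labels near $s$ and $t$.

Given $X$, consider the processes
$$\tilde Z:=Z-M\,\psi\circ\pi_f-M\,\psi'\circ\pi_{f'} .$$
Here $f$ and $f'$ are loops and $M$ is a positive integer. The functions $\psi$ and $\psi'$ are piecewise linear with rational data, take values in $[0,1]$, and have compact supports in $(0,\Delta_f)$ and $(0,\Delta_{f'})$ respectively.

By the Cameron–Martin theorem, each of these countably many processes has a conditional law equivalent to that of $Z$. Almost surely, item 3 of Proposition 6 therefore holds for all of them.

Suppose that $s\in F_f$ and $t\in F_{f'}$ are as in the statement. They are increase points, so they are not pinch times. Hence $s$ is the only time with position $\pi_f(s)$ on $f$, and this position lies in $(0,\Delta_f)$. The same is true of $t$ on $f'$.

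We may thus choose $\psi$ and $\psi'$ equal to $1$ at these positions, in such a way that $\psi\circ\pi_f$ and $\psi'\circ\pi_{f'}$ are supported in disjoint arcs around $s$ and $t$. We take these arcs so small that $Z\ge Z_s$ on the part of the first one to the right of $s$, and on the part of the second one to the left of $t$.

Choose $M\ge Z_s-\min Z$. Then $\tilde Z_s=\tilde Z_t=Z_s-M$, and $\tilde Z\ge Z_s-M$ on the whole arc from $s$ to $t$. The pseudo-metric (5) built from $\tilde Z$ thus identifies $s$ and $t$, although $s\not\simeq t$. This contradicts item 3 of Proposition 6 for $\tilde Z$. ∎
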